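\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{result}[thm]{Result}
\newtheorem{Results}[thm]{Results}
\newtheorem{notaconv}[thm]{Notational Conventions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}\newcommand{\pa}{\partial}
\newcommand{\Pc}{P^{\mathrm{cor}}}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\sgn}{sgn}

\title{The Steklov spectrum of convex plane domains: asymptotics and spectral determination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

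\begin{abstract}
We determine the Steklov eigenvalues of an arbitrary bounded convex plane domain up to an error that tends to zero. No smoothness is assumed. The eigenvalues follow those of a Dirac system on the boundary whose potential is the curvature measure, with the corners weighted nonlinearly. We deduce that the spectrum of any convex domain determines a characteristic function of its corners. As an application, an open dense set of obtuse polygons, and all regular $n$-gons with $n\ge5$ odd, are determined by their Steklov spectra among all convex domains.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Om$ be a bounded Lipschitz domain in the plane with perimeter $L$. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are the numbers $\sigma$ for which the problem
\[
\Delta u=0\ \text{ in }\Om,\qquad \pa_nu=\sigma u\ \text{ on }\pa\Om
\]
has a nonzero solution. Here $\pa_n$ is the outward normal derivative.

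What is known about the large eigenvalues depends strongly on the boundary. If $\Om$ is smooth and simply connected, they agree to infinite order with those of a disk of the same perimeter \cite{Ro,Ed}. The remainder in the Weyl law $\sigma_k\sim\pi k/L$ is bounded under weaker smoothness assumptions \cite{GKLP}, and the Weyl law itself holds for all Lipschitz domains \cite{KLP}. Corners change the spectrum at order one. For curvilinear polygons with angles in $(0,\pi)$, Levitin, Parnovski, Polterovich and Sher \cite{LPPS} proved that $\sigma_k$ is asymptotic to the $k$th root of a trigonometric polynomial built from the side lengths and angles. With Krymski \cite{KLPPS} they showed that this \emph{characteristic polynomial} is a spectral invariant. Galkowski, Malagutti and Wang \cite{GMW} have since treated reflex angles and obtained nearly optimal remainders. These three papers assume finitely many corners joined by smooth arcs.

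Dryden, Gordon, Moreno, Rowlett and Villegas-Blas \cite{DGMRV} applied the characteristic polynomial to convex polygons. They proved that a generic convex $n$-gon is isospectral to only finitely many convex $n$-gons, and that it is determined among convex $n$-gons if all its angles are obtuse. One would like to allow every convex domain as a competitor. This is a real difficulty. Hu, Shi and Tang \cite{HST} have constructed noncongruent isospectral convex domains, so uniqueness can fail in this class. Moreover, a convex domain may have a dense set of corners and singular continuous curvature, and the asymptotic formulas above do not apply to it.

We remove the smoothness assumptions. To every convex domain $\Om$ we attach an explicit even entire function $P_\Om$, defined from its curvature measure, whose zeros are real. Let $\nu_0\le\nu_1\le\cdots$ be its nonnegative zeros.

\begin{result}{\rm [See Definition~\ref{def:P} and Theorem~\ref{thm:main}.]}
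For every bounded convex plane domain, $\sigma_k-\nu_k\to0$ as $k\to\infty$.
\end{result}

\begin{cor}\label{cor:intro}
Every bounded convex plane domain satisfies $\sigma_k=\pi k/L+O(1)$. Its eigenvalues have bounded multiplicities, and its eigenfunctions satisfy $\sup|u|\le C_\Om\|u\|_{L^2(\pa\Om)}$.
\end{cor}

Curvature away from the corners cannot be ignored here. A $C^1$ convex domain has the spectral asymptotics of a disk exactly when the Fourier coefficients of its curvature measure tend to zero (Corollary~\ref{cor:raj}). Nevertheless, the contribution of the corners can always be separated from the rest, and this leads to our inverse results.

\begin{Results}~
\begin{itemize}
\item[(a)] {\rm [See Theorem~\ref{thm:inv}.]} The characteristic polynomial of \cite{LPPS} extends to a spectral invariant of all convex domains.
\item[(b)] {\rm [See Theorem~\ref{thm:unique}.]} Let $\Om$ be a convex polygon with obtuse angles whose side lengths avoid finitely many explicit linear relations, or a regular $n$-gon with $n\ge5$ odd. Then every convex domain that is Steklov isospectral to $\Om$ is congruent to $\Om$.
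\end{itemize}
\end{Results}

To our knowledge, no polygon was previously known to be determined by its Steklov spectrum among all convex domains. We do not settle whether \emph{every} convex polygon is so determined, even among convex polygons, and we obtain no rate of convergence.

The proofs in \cite{LPPS} begin with approximate eigenfunctions. We work with the true eigenfunctions instead. Green's identity shows that each has an amplitude of bounded variation along the boundary. Limits of these amplitudes solve a Dirac system, which bounds the number of eigenvalues in short intervals from above. A deformation to the disk then turns the upper bound into an equality. The use of Dirac operators for this problem comes from \cite{LPPS,GMW}, and passing to limits of high-energy translates is in the spirit of the limit operators of \cite{LS}.

\subsection{Organization of this work}
In \S\ref{s:prelim} we define $P_\Om$ and solve two model problems. We study eigenfunctions in \S\ref{s:eigen}, prove the eigenvalue asymptotics in \S\ref{s:asy}, and prove the inverse results in \S\ref{s:inverse}. Remaining questions are discussed in \S\ref{s:outlook}.

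\section{Preliminaries}\label{s:prelim}

\subsection{The characteristic function of a convex domain}

\begin{notaconv}
A \emph{convex domain} is a nonempty bounded open convex set $\Om\subset\C$. We parametrize $\pa\Om$ counterclockwise by arclength, $x\mapsto z(x)$ with $x\in\R/L\Z$, and regard functions on $\pa\Om$ as functions of $x$. The right derivative of $z$ is $\tau=e^{i\theta}$ with $\theta$ nondecreasing. The \emph{curvature measure} $\kappa=d\theta$ is positive and has mass $2\pi$. Its atoms are the \emph{corners}, and we write
\[
\kappa=\kappa^c+\sum_v(\pi-\alpha_v)\delta_v,
\]
where $\kappa^c$ has no atoms and $\alpha_v\in(0,\pi)$ is the interior angle at $v$. We set
\[
b_v=-\cos\frac{\pi^2}{2\alpha_v},\qquad s_v=\sin\frac{\pi^2}{2\alpha_v}.
\]
\end{notaconv}

As functions of $\alpha$, both $b$ and $s$ are smooth on $(0,\pi]$, and at $\alpha=\pi$ they equal $0$ and $1$. Hence $\sum|b_v|$ and $\prod s_v$ converge.

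\begin{defn}\label{def:P}
Let $m=\frac12\kappa^c+\sum_vb_v\delta_v$. For $0\le y_1<\dots<y_{2r}<L$ put $\ell(y)=\sum_{i=1}^r(y_{2i}-y_{2i-1})$. The \emph{characteristic function} of $\Om$ is
\begin{equation}\label{eq:P}
P_\Om(\lambda)=\cos\lambda L+\sum_{r\ge1}\int_{y_1<\dots<y_{2r}}\cos\big(\lambda(L-2\ell(y))\big)\,dm(y_1)\cdots dm(y_{2r})-\prod_vs_v .
\end{equation}
The \emph{corner function} $\Pc_\Om$ is given by the same formula with the term $\frac12\kappa^c$ omitted from $m$. We list the nonnegative zeros of $P_\Om$ as $\nu_0\le\nu_1\le\cdots$, with multiplicity, counting a zero at the origin with half its multiplicity.
\end{defn}

The $r$th term is at most $e^{L|\im\lambda|}\|m\|^{2r}/(2r)!$ in absolute value, so both functions are even and entire of exponential type. For a curvilinear polygon, $\Pc_\Om$ is the characteristic polynomial in the form given in \cite[Definition 2.2]{DGMRV}. The numbers $\sigma_k$ and $\nu_k$ scale in the same way. \emph{From now on we take $L=2\pi$.}

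\subsection{A Dirac system on the boundary}
Let $\omega\in L^\infty(\kappa)$ satisfy $|\omega|\le1$, with $|\omega|=1$ at the corners, and let $\lambda\in\R$. A function $a:\R/2\pi\Z\to\C$ of bounded variation \emph{solves the system $(\omega,\lambda)$} if
\begin{equation}\label{eq:S1}
\text{the measure }\ da-i\lambda a\,dx-\tfrac i2\,\omega\bar a\,d\kappa^c\ \text{ is carried by the corners,}
\end{equation}
and if at each corner $v$ the one-sided limits $a_\pm=a(v\pm)$ satisfy
\begin{equation}\label{eq:S2}
s_va_+=a_-+ib_v\omega(v)\bar a_-,\qquad s_va_-=a_+-ib_v\omega(v)\bar a_+ .
\end{equation}
Solutions that agree almost everywhere are identified.

We write the system for the vector $Y=(a,\bar a)$ using
\[
J=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad Q=\begin{pmatrix}0&i\omega\\-i\bar\omega&0\end{pmatrix}.
\]
For $\lambda\in\C$ let $M(\lambda)$ be the fundamental matrix, over one period, of the equation $dY=(\lambda J\,dx+Q\,dm)\,Y(x-)$. At a corner this equation multiplies $Y$ by $I+b_vQ(v)$, so $\det M=\prod s_v^2$. Define
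\[
P^\omega_\Om=\tfrac12\tr M-\prod_vs_v .
\]
Solving by iteration shows that $P^\omega_\Om$ is given by \eqref{eq:P} with the cosine in the integral replaced by
\begin{equation}\label{eq:twist}
\tfrac12\Big(e^{i\lambda(L-2\ell(y))}W(y)+e^{-i\lambda(L-2\ell(y))}\overline{W(y)}\Big),\qquad W(y)=\prod_{i=1}^r\omega(y_{2i})\overline{\omega(y_{2i-1})}.
\end{equation}
Thus $P^1_\Om=P_\Om$. More generally, $P_\Om^\omega(\lambda)=P_\Om(n+\lambda)$ if $\omega=e^{-2inx}$ with $n\in\Z$. For the unit disk, $M=\exp(2\pi(\lambda J+Q/2))$, which gives
\begin{equation}\label{eq:disk}
P(\lambda)=\cos\big(2\pi\sqrt{\lambda^2-1/4}\big)-1,\qquad \nu_0=\tfrac12,\qquad\nu_{2n-1}=\nu_{2n}=\sqrt{n^2+1/4}.
\end{equation}

\begin{lemma}\label{lem:dirac}~
\begin{enumerate}
\item[(a)] $e^{-2\pi y}P_\Om^\omega(iy)\to\frac12$ as $y\to+\infty$.
\item[(b)] All zeros of $P_\Om^\omega$ are real.
\item[(c)] The real dimension of the space of solutions of $(\omega,\lambda)$ is at most the order of vanishing of $P_\Om^\omega$ at $\lambda$.
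\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by dominated convergence, since $0<\ell(y)<L$ when $r\ge1$. For (c), note that real-linearly independent functions $a$ give complex-linearly independent vectors $Y$.

Suppose first that no $s_v$ vanishes. Then \eqref{eq:S2} reads $Y(v+)=s_v^{-1}(I+b_vQ)Y(v-)$. The monodromy matrix is $T=M/\prod s_v$. It has determinant one, so
\[
\det(T-I)=-2P_\Om^\omega\Big/\prod s_v .
\]
Periodic solutions correspond to $\ker(T-I)$, which proves (c). Along any solution, with $\lambda$ complex, the function $|Y_1|^2-|Y_2|^2$ has no jumps and has derivative $-2\im\lambda\,|Y|^2$. A nonzero periodic solution therefore requires $\im\lambda=0$, which proves (b).

Now let $v_1,\dots,v_r$ be the corners with $s_v=0$, in cyclic order. There are finitely many, as their angles are at most $\pi/2$. Perturbing these angles in the formula for $P^\omega_\Om$ and applying Hurwitz's theorem gives (b). For (c), write the rank one Hermitian matrix $I+b_{v_i}Q(v_i)$ as $e_ie_i^*$. Conditions \eqref{eq:S2} say that $Y(v_i+)\in\C e_i$ and $e_i^*Y(v_i-)=0$, so the arcs $(v_i,v_{i+1})$ decouple. If $M_i(\lambda)$ is the fundamental matrix across the $i$th open arc, then $P^\omega_\Om=\frac12\prod_ie_{i+1}^*M_ie_i$. Each arc carries at most one independent solution, and only when its factor vanishes.
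\end{proof}

We write $\Om_j\to\Om$ if these are convex domains of perimeter $2\pi$ whose curvature measures converge in total variation. After rigid motions, $\tau_j\to\tau$ uniformly, so the inradii are bounded below. The domains are then uniformly Lipschitz, and chord length is uniformly comparable to distance in $\R/2\pi\Z$.

\begin{lemma}\label{lem:compact}
Let $\Om_j\to\Om$ and $n_j\in\Z$. Along a subsequence, $e^{-2in_jx}$ converges weak-$*$ in $L^\infty(\kappa)$ to some $\omega$ as above. Whenever this convergence holds, $P_{\Om_j}(n_j+\cdot\,)\to P^\omega_\Om$ locally uniformly in $\C$.
\end{lemma}

\begin{proof}
The first claim holds because $L^1(\kappa)$ is separable and weak-$*$ convergence implies convergence at each atom. The angles stay bounded below. Hence $m_j\to m$ in total variation and the products $\prod s_v$ converge, so $P_{\Om_j}-P_\Om\to0$ uniformly on horizontal strips. Finally, the products $W$ in \eqref{eq:twist} converge weak-$*$ in $L^\infty(|m|^{\otimes 2r})$ for each $r$, and the series converges uniformly in $j$.
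\end{proof}

\subsection{The half-plane and the sector}
By a \emph{bounded solution} on a half-plane or sector we mean a real, bounded, continuous function on its closure that is locally in $H^1$ and satisfies $\Delta u=0$, $\pa_nu=u$ weakly. For any weak solution with $\pa_nu=\mu u$, Green's identity gives
\begin{equation}\label{eq:green}
\int u\,\big(\tau g'-i\mu g\big)\,dx=0
\end{equation}
for $g$ holomorphic near the closure of the domain. The integral is over the boundary, where $\pa_ng=-i\tau g'$. On a sector we use \eqref{eq:green} only for exponentially decaying $g$, which is allowed because the energy of a bounded solution on unit disks is uniformly bounded.

\begin{lemma}\label{lem:half}
The bounded solutions on $\{\im\zeta>0\}$ are the functions $\re(fe^{i\zeta})$ with $f\in\C$.
\end{lemma}

\begin{proof}
Write $\zeta=x+iy$. By elliptic regularity, $u_y+u$ is a bounded harmonic function that vanishes on the boundary, so it is zero. Thus $u=e^{-y}h(x)$ with $h''=-h$.
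\end{proof}

The phase shifts in the next lemma go back to Peters \cite{Pe} and are the basis of \cite{LPPS}. We need them for every bounded solution, so we give a proof.

\begin{lemma}\label{lem:sector}
Let $u$ be a bounded solution on a sector of angle $\alpha\in(0,\pi)$. Let $x$ be counterclockwise arclength measured from the vertex, and suppose that $u(x)=\re(f_\pm e^{ix})+o(1)$ as $x\to\pm\infty$. With $b=-\cos\frac{\pi^2}{2\alpha}$ and $s=\sin\frac{\pi^2}{2\alpha}$, we have
\[
sf_+=f_-+ib\bar f_-,\qquad sf_-=f_+-ib\bar f_+ .
\]
If $f_+=f_-=0$, then $u=0$.
\end{lemma}

\begin{proof}
Take the sector $|\arg\zeta|<\alpha/2$ and put $\gamma=\pi/\alpha>1$. Splitting $u$ into even and odd parts, we may assume that $u(-x)=\varepsilon u(x)$ with $\varepsilon=\pm1$. Then $f_-=\varepsilon\bar f_+$. Let $H(p)=\int_0^\infty u(x)e^{-px}dx$ for $\re p>0$. Applying \eqref{eq:green} to $g(\zeta)=\exp(-pe^{-i\alpha/2}\zeta)$ gives
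\begin{equation}\label{eq:fe}
(p-i)H(p)=\varepsilon\,(e^{-i\alpha}p+i)\,H(e^{-i\alpha}p),\qquad \alpha-\tfrac\pi2<\arg p<\tfrac\pi2 .
\end{equation}

We solve \eqref{eq:fe} on $S=\{p\ne0:|\arg p|\le\alpha/2\}$. The function $A(\rho)=\arg(\rho e^{i\alpha/2}-i)$ increases from $-\pi/2$ to $\alpha/2$ on $(0,\infty)$, and
\begin{equation}\label{eq:A}
A(\rho)+A(1/\rho)=(\alpha-\pi)/2 .
\end{equation}
Let $X$ be a zero-free holomorphic function on $S$, positive on the real axis, whose argument is the bounded harmonic function with boundary values
\[
\arg X(\rho e^{\pm i\alpha/2})=\mp\big(A(\rho)+(1-\varepsilon)\pi/4\big).
\]
Then $X$ satisfies \eqref{eq:fe} on the ray $\arg p=\alpha/2$. In the coordinate $\log p$, the boundary values tend to constants at both ends and their derivatives tend to zero. The Cauchy--Riemann equations therefore give, uniformly in $S$,
\[
|X|=|p|^{(1+\varepsilon)\gamma/2+o(1)}\quad(p\to0),\qquad |X|=|p|^{-1-(1-\varepsilon)\gamma/2+o(1)}\quad(p\to\infty).
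\]
The quotient $H/X$ takes equal values on the two edges of $S$, so it is a holomorphic function of $p^{2\gamma}\in\C\setminus\{0\}$. Since $|H|\le C/|p|$ on $S$, the quotient is $O(|p|^{-1-\gamma-o(1)})$ at $0$ and $O(|p|^{\gamma+o(1)})$ at $\infty$. As $1+\gamma<2\gamma$, both singularities are removable, and $H$ is a constant multiple of $X$.

By \eqref{eq:A}, the bounded harmonic function $\arg X(p)-\arg X(1/p)$ equals $(\varepsilon\gamma-1)\arg p$ on the edges, and hence in $S$. Therefore
\[
H(p)=p^{\varepsilon\gamma-1}H(1/p)\qquad(\re p>0).
\]
The assumed asymptotics of $u$ give $(p-i)H(p)\to f_+/2$ as $p\to i$ nontangentially, and $(p+i)H(p)\to\bar f_+/2$ as $p\to-i$. It follows that $f_+=e^{i\pi(\varepsilon\gamma-1)/2}\bar f_+$. Since $e^{i\pi(\gamma-1)/2}=s+ib$, this says that $f_+=(s+i\varepsilon b)f_-$. Together with $\bar f_\mp=\varepsilon f_\pm$, we obtain the two stated relations.

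Finally suppose that $u\ne0$. Its boundary values are not zero, so $H$ has no zeros in $S$. Repeated use of \eqref{eq:fe} shows that $H$ has no zeros for $-\alpha/2\le\arg p<\pi/2$. Letting $p\to i$ in \eqref{eq:fe} gives $f_+=2\varepsilon i(1+e^{-i\alpha})H(ie^{-i\alpha})\neq0$.
\end{proof}

\section{Eigenfunctions with large eigenvalue}\label{s:eigen}

We use a standard regularity fact. On a Lipschitz domain, Steklov eigenfunctions are continuous up to the boundary. Also, a bounded harmonic function with bounded Neumann data satisfies local $H^1$ and H\"older estimates up to the boundary, with constants depending only on these bounds and the Lipschitz character. This is De Giorgi's theorem after flattening and reflection; see \cite{Ni}.

\subsection{The amplitude of an eigenfunction}
Let $\phi(\zeta)=-\frac e\pi(\zeta+i)^{-2}$. By residues,
\begin{equation}\label{eq:phi}
\int_\R e^{-it}\phi(t)\,dt=2,\qquad \int_\R e^{it}\phi(t)\,dt=\int_\R e^{it}\phi'(t)\,dt=\int_\R e^{it}\,t\,\phi'(t)\,dt=0 .
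\end{equation}
Let $u$ be a real eigenfunction of a convex domain, with eigenvalue $\mu\ge1$ and $\sup|u|=1$. Define
\[
\zeta(x,y)=\mu\,\overline{\tau(x)}\,\big(z(y)-z(x)\big),\qquad U(x)=\mu\int u(y)\,\phi(\zeta(x,y))\,dy .
\]
By convexity $\im\zeta\ge0$, and so
\begin{equation}\label{eq:decay}
|\zeta(x,y)+i|\ge c\,(1+\mu|y-x|),
\end{equation}
where $|y-x|$ is distance on the circle. This remains true if $\tau(x)$ is replaced by any supporting direction at a corner $x$. In particular $|U|\le C$. Constants in this section depend only on a lower bound for the inradius. For the half-plane solution $u(x)=\re(fe^{ix})$, with $\mu=1$, the same formula and \eqref{eq:phi} give $\overline{U(x)}=fe^{ix}$.

\begin{lemma}\label{lem:BV}
We have $dU+i\mu U\,dx=R\,dx+S\,d\kappa$, where
\[
R(x)=\mu^2\int u(y)\big(\overline{\tau(x)}\tau(y)-1\big)\phi'(\zeta)\,dy,\qquad S(x)=-i\mu\int u(y)\,\zeta\,\phi'(\zeta)\,dy .
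\]
At a corner, $S$ is to be averaged over the supporting directions. For every arc $I$,
\begin{equation}\label{eq:var}
\Var_I\big(e^{i\mu x}U\big)\le C\int\frac{d\kappa(v)}{1+\mu\dist(v,I)} .
\end{equation}
\end{lemma}

\begin{proof}
The chain rule gives $dU=-\mu^2\big(\int u\,\phi'(\zeta)\,dy\big)dx+S\,d\kappa$. The function $g(z)=\phi\big(\mu\overline{\tau(x)}(z-z(x))\big)$ is holomorphic near $\overline\Om$, and \eqref{eq:green} for this $g$ reads
\[
\mu^2\int u(y)\,\overline{\tau(x)}\tau(y)\,\phi'(\zeta)\,dy=i\mu U(x).
\]
Adding the two identities proves the formula.

By \eqref{eq:decay}, $|S|\le C$. Also $|\overline{\tau(x)}\tau(y)-1|$ is at most the curvature of the shorter closed arc from $x$ to $y$. If that arc contains $v$, then $|y-x|\ge|v-x|$. Integrating first in $y$ and using \eqref{eq:decay}, we get
\[
\int_I|R|\,dx\le C\int d\kappa(v)\int_I\frac{\mu\,dx}{(1+\mu|x-v|)^2},
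\]
and \eqref{eq:var} follows.
\end{proof}

\subsection{Limits of amplitudes}

\begin{prop}\label{prop:limit}
Let $\Om_j\to\Om$, and let $n_j\to\infty$ be integers with $e^{-2in_jx}\to\omega$ weak-$*$ in $L^\infty(\kappa)$. Let $u_j$ be a real eigenfunction of $\Om_j$ with $\sup|u_j|=1$, whose eigenvalue $\mu_j$ satisfies $\mu_j-n_j\to\lambda$. Then there is a nonzero solution $a$ of the system $(\omega,\lambda)$ such that, along a subsequence,
\[
u_j-\re\big(a\,e^{in_jx}\big)\to0\quad\text{in }L^2(\R/2\pi\Z).
\]
\end{prop}

\begin{proof}
Put $a_j=e^{-in_jx}\overline{U_j}$. By Lemma~\ref{lem:BV} these functions are uniformly bounded and have uniformly bounded variation. By Helly's theorem we may assume that $a_j\to a$ at every point.

\emph{Step 1: blow-up.} Let $v_j\to v$. Move the boundary point $v_j$ to the origin, rotate, and dilate by $\mu_j$. For each $K$, the $\kappa_j$-measure of $\{x\neq v:|x-v_j|\le K/\mu_j\}$ tends to zero. Hence the rescaled domains, and their boundary parametrizations, converge locally to those of
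\begin{itemize}
\item[(H)] a half-plane, if $v$ is not a corner of $\Om$ or if $\mu_j|v_j-v|\to\infty$;
\item[(S)] a sector of angle $\alpha_v$, if $v_j=v$ is a corner of $\Om$.
\end{itemize}
By the H\"older and $H^1$ estimates, a subsequence of the rescaled $u_j$ converges locally uniformly to a bounded solution on the limit domain. By \eqref{eq:decay} and dominated convergence, the rescaled $U_j$ converge to the amplitude of this solution, away from the vertex. In case (H), Lemma~\ref{lem:half} identifies every such limit. So along the whole sequence
\begin{equation}\label{eq:flat}
u_j(v_j+t/\mu_j)-\re\big(\overline{U_j(v_j)}\,e^{it}\big)\to0\quad\text{locally uniformly in }t .
\end{equation}
Taking $t=0$ and $v_j=v$ not a corner gives the asserted $L^2$ convergence.

We also record a consequence of \eqref{eq:var}. If $v_j\ge v$ and $\delta>0$ is small, then
\begin{equation}\label{eq:near}
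\limsup_j\ \Var_{[v_j,v+\delta]}\big(e^{i\mu_jx}U_j\big)\le C\kappa\big((v,v+2\delta]\big)+C\limsup_j\frac{\kappa(\{v\})}{1+\mu_j(v_j-v)} .
\end{equation}
The same estimate holds to the left of $v$.

\emph{Step 2: equation \eqref{eq:S1}.} Let $\chi$ be a continuous function on the circle. By Lemma~\ref{lem:BV},
\[
\int\chi\,\big(d\bar a_j+i(\mu_j-n_j)\bar a_j\,dx\big)=\int\chi\,e^{in_jx}\,(R_j\,dx+S_j\,d\kappa_j).
\]
In $R_j$ write $\tau_j(y)-\tau_j(x)=i\int_x^y\tilde\tau_j\,d\kappa_j$ along the shorter arc. Here $\tilde\tau_j=\tau_j$ except at corners, where it is the average of the supporting directions. By Fubini's theorem the right side becomes $\int E_j\,d\kappa_j$, with
\[
E_j(v)=\chi(v)e^{in_jv}S_j(v)+i\mu_j^2\,\tilde\tau_j(v)\iint\sgn(y-x)\,\chi(x)\,e^{in_jx}\,\overline{\tau_j(x)}\,u_j(y)\,\phi'(\zeta)\,dx\,dy .
\]
The double integral is over pairs whose shorter arc contains $v$, and the sign is the orientation of that arc. By \eqref{eq:decay}, the $E_j$ are uniformly bounded and $\limsup|E_j(v)|\le C|\chi(v)|$.

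If $v$ is not a corner of $\Om$, we rescale at $v$ and use \eqref{eq:flat}. Since $n_j/\mu_j\to1$, we find
\[
E_j(v)=\chi(v)e^{in_jv}\,\mathcal E\Big[\re\big(\overline{U_j(v)}e^{it}\big)\Big]+o(1),
\]
where
\[
\mathcal E[h]=-i\int_\R h(t)\,t\,\phi'(t)\,dt+i\int_\R\phi'(t)\int_{-t}^0e^{i\xi}h(\xi+t)\,d\xi\,dt .
\]
For $h=e^{-it}$ the two terms cancel. For $h=e^{it}$, \eqref{eq:phi} gives
\[
\mathcal E[h]=\tfrac12\int_\R\phi'(t)\,(e^{it}-e^{-it})\,dt=-i .
\]
Thus $E_j(v)=-\frac i2\chi(v)e^{2in_jv}a_j(v)+o(1)$. We may replace $\kappa_j$ by $\kappa$ in $\int E_j\,d\kappa_j$ with error $o(1)$. Dominated convergence and the definition of $\omega$ then yield
\[
\Big|\int\chi\,\big(d\bar a+i\lambda\bar a\,dx+\tfrac i2\bar\omega a\,d\kappa^c\big)\Big|\le C\sum_v|\chi(v)|\,\kappa(\{v\}).
\]
As $\chi$ is arbitrary, this is the complex conjugate of \eqref{eq:S1}.

\emph{Step 3: conditions \eqref{eq:S2}.} Fix a corner $v$. Pass to a subsequence along which $e^{in_jv}\to\eta$ and the blow-up (S) converges to a solution $u$ with amplitude $U$. Note that $\bar\eta^2=\omega(v)$. Apply \eqref{eq:near} with $v_j=v+x/\mu_j$ for fixed $x>0$, and then let $\delta\to0$. Together with the same argument on the left, this gives
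\[
\big|e^{ix}U(x)-\overline{\eta\,a(v\pm)}\big|\le\frac C{1+|x|}\qquad(\pm x>0).
\]
Moreover $u(x)-\re U(x)\to0$ as $|x|\to\infty$. Otherwise a diagonal sequence would contradict \eqref{eq:flat} at points $v_j\to v$ with $\mu_j|v_j-v|\to\infty$. So Lemma~\ref{lem:sector} applies with $f_\pm=\eta\,a(v\pm)$, and its relations are \eqref{eq:S2}.

\emph{Step 4: $a\ne0$.} By the maximum principle there are boundary points $v_j$ with $|u_j(v_j)|=1$. We may assume that $v_j\to v$. If $v$ is a corner and $\mu_j|v_j-v|$ is bounded along a subsequence, the sector solution in Step 3 is not zero. By Lemma~\ref{lem:sector}, $a(v+)$ or $a(v-)$ is not zero. In the remaining case (H) holds, and \eqref{eq:flat} gives $\liminf|U_j(v_j)|\ge1$. We may assume that $v_j\ge v$. Then \eqref{eq:near}, with $\delta\to0$, gives $|a(v+)|\ge1$.
\end{proof}

\begin{cor}\label{cor:upper}
Let $\Om_j$, $n_j$ and $\omega$ be as in Proposition~\ref{prop:limit}. Suppose that each $\Om_j$ has $d$ eigenvalues, counted with multiplicity, of the form $n_j+\lambda+o(1)$. Then $P^\omega_\Om$ vanishes at $\lambda$ to order at least $d$.
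\end{cor}

\begin{proof}
Choose orthogonal eigenfunctions $u_j^1,\dots,u_j^d$ with supremum one, and let $a^1,\dots,a^d$ be their limits along a common subsequence. By the Riemann--Lebesgue lemma,
\begin{equation}\label{eq:inner}
\int u_j^i\,u_j^l\,dx\to\tfrac12\re\int a^i\,\overline{a^l}\,dx .
\end{equation}
So the $a^i$ are nonzero and orthogonal for the real inner product. Apply Lemma~\ref{lem:dirac}(c).
\end{proof}

\section{Eigenvalue asymptotics for convex domains}\label{s:asy}

\begin{thm}\label{thm:main}
For every convex domain $\Om$, we have $\sigma_k(\Om)-\nu_k(\Om)\to0$ as $k\to\infty$.
\end{thm}

Corollary~\ref{cor:upper} shows that there are not too many eigenvalues. To see that none are missing, and to fix the indices, we deform $\Om$ to the disk.

\begin{lemma}\label{lem:path}
There are convex domains $\Om_t$, $0\le t\le1$, of perimeter $2\pi$, such that $\Om_0$ is the unit disk, $\Om_1=\Om$, and $t\mapsto\kappa_t$ is continuous in total variation. Each $\kappa_t$ is absolutely continuous with respect to $\kappa+dx$. Each $\sigma_k(\Om_t)$ and each $\nu_k(\Om_t)$ is continuous in $t$.
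\end{lemma}

\begin{proof}
Let $\theta_t=(1-t)x+t\theta(x)$, and let $\rho_t$ be the image of $dx/2\pi$ under $e^{i\theta_t}$. This probability measure has no atoms if $t<1$. If $t=1$, its atoms have mass less than $1/2$, since a segment in $\pa\Om$ is shorter than half the perimeter. Hence $\rho_t$ has a conformal barycenter \cite{DE}, that is, a unique $w_t$ in the unit disk with
\[
\int\frac{\xi-w_t}{1-\bar w_t\xi}\,d\rho_t(\xi)=0 .
\]
It is the minimum point of $w\mapsto\int\log\frac{|\xi-w|^2}{1-|w|^2}\,d\rho_t(\xi)$, which is proper and strictly convex along hyperbolic geodesics. So $w_t$ is continuous in $t$, and $w_0=w_1=0$.

Put $\tau_t=(e^{i\theta_t}-w_t)/(1-\bar w_te^{i\theta_t})$. This unit vector has mean zero and turns monotonically through $2\pi$, strictly so for $t<1$. It is therefore the unit tangent of a convex domain $\Om_t$. Its angle is $h_t\circ\theta_t$, where $h_t$ is the lift of a M\"obius map and is continuous in $t$ in the $C^1$ norm. The chain rule shows that $\kappa_t$ has a density with respect to $\kappa+dx$ that is continuous in $t$ in the supremum norm.

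For $t'$ near $t$, place the two domains around a common interior origin. The map $r\,z_t(x)\mapsto r\,z_{t'}(x)$, $0\le r\le1$, preserves boundary arclength, and its bi-Lipschitz constant tends to one as $t'\to t$. The min-max principle gives the continuity of $\sigma_k$. The continuity of $\nu_k$ follows from Hurwitz's theorem, since $P_{\Om_t}$ is even and has only real zeros. There are infinitely many zeros, by Lemma~\ref{lem:dirac}(a) and Hadamard's factorization theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $P_t$, $\sigma_k(t)$ and $\nu_k(t)$ for the data of $\Om_t$. We first establish three statements that are uniform in $t$.
\begin{enumerate}
\item[(i)] There is $B$ such that every closed interval of length one contains at most $B$ zeros of $P_t$. Set $\delta_0=1/(8B+8)$.
\item[(ii)] There is $\eta>0$ such that, if $|t-t'|\le\eta$, every zero of $P_{t'}$ lies within $\delta_0$ of a zero of $P_t$.
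\item[(iii)] For each $\delta>0$ there is $\Lambda_\delta$ such that every closed interval $I\subset[\Lambda_\delta,\infty)$ of length at most $2$ satisfies
\[
\#\{k:\sigma_k(t)\in I\}\le\#\{k:\dist(\nu_k(t),I)<\delta\}.
\]
\end{enumerate}
Suppose that one of them fails along a sequence. By Lemma~\ref{lem:compact}, we may assume that $t_j\to t$ and that suitable integer translates $P_{t_j}(n_j+\cdot\,)$ converge to $P^\omega_{\Om_t}$, which is not identically zero. Hurwitz's theorem then contradicts the failure of (i). It also contradicts the failure of (ii), because the translates for $t_j$ and $t_j'$ have the same limit. For (iii), assume that $I_j-n_j$ converges to a closed interval containing exactly $d$ zeros of the limit. The right side of (iii) is eventually at least $d$, so $I_j$ contains at least $d+1$ eigenvalues. After translation, a subsequence of these converges, which contradicts Corollary~\ref{cor:upper}.

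Call $\lambda$ \emph{$\delta$-clear at $t$} if its distance from the zeros of $P_t$ is at least $\delta$. By (i), every interval of length one contains a $4\delta_0$-clear point. Put
\[
D_t(\lambda)=\#\{k:\nu_k(t)<\lambda\}-\#\{k:\sigma_k(t)<\lambda\}.
\]
Let $\delta\le\delta_0$. By (iii), no $\delta$-clear point above $\Lambda_\delta$ is an eigenvalue. Applying (iii) to a chain of intervals with $\delta$-clear endpoints shows that
\begin{equation}\label{eq:mono}
D_t\ \text{ is nondecreasing on the $\delta$-clear points above }\Lambda_\delta .
\end{equation}

Call $t$ \emph{good} if, for every $\delta\le\delta_0$, the function $D_t$ vanishes at all sufficiently large $\delta$-clear points. By \eqref{eq:disk}, $t=0$ is good. Suppose that $t$ is good and $|t'-t|\le\eta$. Let $\lambda$ be large and $4\delta_0$-clear at $t$. By (ii), $\lambda$ is $\delta_0$-clear at every parameter between $t$ and $t'$. So no $\nu_k$ and no $\sigma_k$ crosses $\lambda$, and $D_{t'}(\lambda)=D_t(\lambda)=0$. Such points $\lambda$ are unbounded, and \eqref{eq:mono} shows that $t'$ is good. After finitely many steps we find that $t=1$ is good.

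Thus, for large $k$, no $\delta$-clear point lies strictly between $\sigma_k$ and $\nu_k$. By (i), every interval longer than $2B\delta$ contains a $\delta$-clear point. Hence $|\sigma_k-\nu_k|\le2B\delta$ for large $k$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
During one step of length $\eta$, no $\nu_k$ crosses a point that was $4\delta_0$-clear at the start of the step. So $\nu_k(1)-\nu_k(0)$ is bounded, and $\sigma_k=k/2+O(1)$. The bound on multiplicities follows from Theorem~\ref{thm:main} and (i). Finally, by Proposition~\ref{prop:limit} and \eqref{eq:inner}, eigenfunctions with supremum one and eigenvalues tending to infinity cannot tend to zero in $L^2(\pa\Om)$. On finitely many eigenspaces the two norms are equivalent.
\end{proof}

\begin{cor}\label{cor:raj}
Let $\Om$ be a convex domain of perimeter $2\pi$ without corners. Then $\sigma_k-\lceil k/2\rceil\to0$ if and only if $\int e^{-inx}d\kappa\to0$ as $n\to\infty$.
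\end{cor}

\begin{proof}
Suppose that the Fourier coefficients of $\kappa$ tend to zero. By the density of trigonometric polynomials in $L^1(\kappa+dx)$, the same holds for every measure absolutely continuous with respect to $\kappa+dx$. So along the path of Lemma~\ref{lem:path} every limit $\omega$ with $n_j\to\infty$ is zero. Hence $P_t(n+\lambda)\to\cos2\pi\lambda-1$, uniformly in $t$ and locally uniformly in $\lambda$. For large $k$, then, $\nu_k(t)$ stays close to one integer for all $t$, and by \eqref{eq:disk} that integer is $\lceil k/2\rceil$.

Conversely, if the coefficients do not tend to zero, then $e^{-2in_jx}\to\omega\neq0$ weak-$*$ for some $n_j\to\infty$. Letting $j\to\infty$ and then $l\to\infty$ in $e^{-2i(n_j-n_l)x}$, we see that $|\omega|^2$ is the limit along another sequence $n_j'\to\infty$. Therefore
\[
P_\Om(n'_j)\to P_\Om^{|\omega|^2}(0)=\cosh\Big(\tfrac12\int|\omega|^2d\kappa\Big)-1>0 .
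\]
By Theorem~\ref{thm:main}, the eigenvalues stay away from the integers $n_j'$.
\end{proof}

For example, let $\kappa$ consist of two antipodal copies of the middle-thirds Cantor measure, each of mass $\pi$. The resulting convex domain is $C^1$, but it does not have the spectral asymptotics of a disk.

\section{Spectral determination of polygons among convex domains}\label{s:inverse}

We call $\Om$ and $\Om'$ \emph{asymptotically isospectral} if $\sigma_k(\Om)-\sigma_k(\Om')\to0$. By Corollary~\ref{cor:intro}, such convex domains have the same perimeter.

\subsection{The corner function is a spectral invariant}

\begin{thm}\label{thm:inv}
If $\Om$ and $\Om'$ are asymptotically isospectral convex domains, then $\Pc_\Om=\Pc_{\Om'}$.
\end{thm}

\begin{proof}
Let $\rho$ be the sum of the non-atomic parts of the two curvature measures. For each $f\in L^1(\rho)$, Wiener's lemma shows that $\int e^{-2inx}f\,d\rho\to0$ along a set of integers of density one. On the other hand, given finitely many points $v$ and $\delta>0$, the integers $n$ with $|e^{-2inv}-1|<\delta$ at all these points have positive lower density. A diagonal argument gives $n_j\to\infty$ such that $e^{-2in_jx}$ tends to $1$ at every corner of either domain and tends to $0$ weak-$*$ in $L^\infty(\rho)$.

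By Lemma~\ref{lem:compact}, $P_\Om(n_j+\cdot\,)\to\Pc_\Om$ and $P_{\Om'}(n_j+\cdot\,)\to\Pc_{\Om'}$. By Theorem~\ref{thm:main}, $\nu_k(\Om)-\nu_k(\Om')\to0$. So the two limits have the same zeros, with multiplicity. As in \cite{KLPPS}, we finish with Hadamard's theorem. Both functions are even and of exponential type, so they are proportional, and Lemma~\ref{lem:dirac}(a) shows that they are equal.
\end{proof}

\subsection{Obtuse polygons}
We call a convex polygon \emph{obtuse} if all its angles exceed $\pi/2$. It then has at least five sides, and $0<b_v<1$ at each vertex. We say that its side lengths $\ell_1,\dots,\ell_n$ are \emph{generic} if
\[
\sum k_i\ell_i\ne0\quad\text{for every nonzero }k\in\Z^n\text{ with }\max|k_i|\le3 .
\]
For each $n\ge5$ this defines an open dense subset, of full measure, of the space of obtuse $n$-gons.

\begin{thm}\label{thm:unique}
Let $\Om$ be an obtuse polygon with generic side lengths, or a regular $n$-gon with $n\ge5$ odd. Every convex domain that is asymptotically isospectral to $\Om$ is congruent to $\Om$. In particular, $\Om$ is determined by its Steklov spectrum among all convex domains.
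\end{thm}

A competitor could have infinitely many corners, and terms of opposite sign could cancel in its corner function. The next lemma uses convexity to exclude such cancellation.

\begin{lemma}\label{lem:positive}
Let $\Om$ be an obtuse polygon and let $\Om'$ be a convex domain with $\Pc_{\Om'}(0)=\Pc_\Om(0)$. Then $b_v\ge0$ at every corner of $\Om'$.
\end{lemma}

\begin{proof}
For a corner with exterior angle $\vartheta=\pi-\alpha$, put
\[
\gamma=\frac\pi{\pi-\vartheta},\qquad p=\sqrt2\,\sin\frac{\pi\gamma}4,\qquad q=\sqrt2\,\cos\frac{\pi\gamma}4 .
\]
Then $p^2=1+b$, $q^2=1-b$ and $pq=s$. Hence, for any convex domain,
\[
\Pc(0)=\tfrac12\prod(1+b_v)+\tfrac12\prod(1-b_v)-\prod s_v=\tfrac12\Big(\prod p_v-\prod q_v\Big)^2 .
\]
For $0\le\vartheta<\pi/2$, that is, $1\le\gamma<2$, we have
\[
\frac{d\log p}{d\vartheta}=\frac{\gamma^2}4\cot\frac{\pi\gamma}4,\qquad \frac{d\log q}{d\vartheta}=-\frac{\gamma^2}4\tan\frac{\pi\gamma}4\le-\frac14 .
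\]
The first derivative is log-concave in $\gamma$. It starts at $1/4>(\log2)/\pi$ and ends at $0$. So $\log p-(\log2)\vartheta/\pi$ first increases and then decreases. It vanishes at $\vartheta=0$ and $\vartheta=\pi/2$, and is therefore nonnegative. The exterior angles of $\Om$ sum to $2\pi$, so
\begin{equation}\label{eq:low}
\prod p_v-\prod q_v\ge4-e^{-\pi/2}>3.79\qquad\text{for }\Om .
\end{equation}

Next, $\cot(\pi\gamma/4)\le2-\gamma$ on $[1,2]$, so the first derivative is at most $\gamma^2(2-\gamma)/4\le8/27$. Since $|p|\le\sqrt2=p(\pi/2)$, the bound $|p|\le e^{8\vartheta/27}$ holds for all $\vartheta\in[0,\pi)$.

Suppose that $\Om'$ has a corner with $b<0$. Such a corner has $\vartheta>2\pi/3$ and $|p|<1$. The other exterior angles sum to less than $4\pi/3$, so
\[
A:=\prod|p_v|\le e^{32\pi/81}<3.46 .
\]
There are at most two corners with $b<0$, and $|q|\le1$ at all the others. Thus $A':=\prod|q_v|\le2$. Also $AA'\le1$. It follows that $A+A'\le\max(5/2,\ 3.46+1/3.46)<3.75$, which contradicts \eqref{eq:low}.
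\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\Om'$ be a convex domain that is asymptotically isospectral to $\Om$. By Theorem~\ref{thm:inv} and Lemma~\ref{lem:positive}, $\Pc_{\Om'}=\Pc_\Om$ and all the numbers $b_v$ of $\Om'$ are nonnegative. Call a corner \emph{visible} if $b_v>0$.

The function $\Pc_{\Om'}$ is an absolutely convergent cosine series, and its nonconstant terms cannot cancel. Two visible corners joined by an arc of length $d\neq L/2$ contribute the frequency $|L-2d|$. Since $\Pc_\Om$ has finitely many frequencies, $\Om'$ has a finite number $r$ of visible corners. Also $r\ge2$, since $\Pc_\Om$ has positive frequencies other than $L$. Let $\ell'_1,\dots,\ell_r'$ be the lengths of the arcs between the visible corners.

For a set $A$ of these arcs, let $\ell'(A)$ be its total length. Let $w'(A)>0$ be the product of $b_v$ over the corners that separate an arc in $A$ from an arc not in $A$. Define $\ell(A)$ and $w(A)$ in the same way for sets of sides of $\Om$. Then
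\[
\Pc_{\Om'}(\lambda)=\tfrac12\sum_Aw'(A)\cos\big(\lambda(L-2\ell'(A))\big)-\prod_vs_v ,
\]
and similarly for $\Om$. Comparing coefficients gives
\begin{equation}\label{eq:coeff}
\sum_{\ell'(A)=x}w'(A)=\sum_{\ell(A)=x}w(A)\qquad\text{for every }x\ne L/2 .
\end{equation}
Let $\Sigma$ be the set of values of $\ell(A)$. By \eqref{eq:coeff}, every $\ell'(A)$ lies in $\Sigma\cup\{L/2\}$, and every element of $\Sigma\setminus\{L/2\}$ is some $\ell'(A)$.

Under either hypothesis on $\Om$,
\begin{equation}\label{eq:half}
L/2\ \text{ is neither a sum nor a difference of two elements of }\Sigma .
\end{equation}
For generic lengths, doubling such an equation gives a relation whose coefficients are odd and at most $3$ in absolute value. For a regular polygon, \eqref{eq:half} holds because $n$ is odd.

We claim that no arc has length $L/2$. Suppose that $\ell_1'=L/2$. If $r=2$, then $\Sigma\subset\{0,L/2,L\}$, which is false. If $r>2$, then $\ell'_2$ and $L/2+\ell_2'$ both lie in $\Sigma$, contrary to \eqref{eq:half}. So every $\ell_i'$ lies in $\Sigma$.

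\emph{Generic lengths.} Write $\ell'_i=\ell(A_i)$. For $i\neq j$, \eqref{eq:half} gives $\ell(A_i)+\ell(A_j)\in\Sigma$, and genericity forces $A_i\cap A_j=\emptyset$. The lengths sum to $L$, so the $A_i$ partition the set of sides. Each side length is a sum of some of the $\ell'_i$, so every $A_i$ consists of one side. We may therefore identify the arcs of $\Om'$ with the sides of $\Om$ by their lengths, and \eqref{eq:coeff} becomes $w'=w$.

We now read off the cyclic order from the coefficients, as in \cite{KLPPS}. The ratio $w(\{i\})w(\{j\})/w(\{i,j\})$ equals $b_v^2$ if the sides $i$ and $j$ meet at $v$, and equals $1$ if they do not meet. The same is true for $w'$. For $\Om$ the ratio differs from $1$ for exactly $n$ pairs. So these are also the $n$ adjacent pairs of arcs of $\Om'$, and corresponding corners have the same $b_v$.

\emph{Regular polygons.} Let $\ell$ be the side length, and let $b$ and $s$ be the common values at the vertices. The visible corners of $\Om'$ lie among $n$ points spaced $\ell$ apart. Let $b_1,\dots,b_n\ge0$ be the values at these points in cyclic order, with $b_i=0$ where there is no visible corner. Equation \eqref{eq:coeff} at $x=\ell$ gives $\sum b_ib_{i+1}=nb^2$. Since $n$ is odd, no set of arcs has length $L/2$, and comparing constant terms gives $\prod(1-b_i^2)=s^{2n}=(1-b^2)^n$. By the inequality of arithmetic and geometric means,
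\[
\sum b_i^2\le nb^2=\sum b_ib_{i+1}.
\]
Hence $\sum(b_i-b_{i+1})^2=0$, and every $b_i$ equals $b$.

\emph{Conclusion.} In both cases, after a rotation and possibly a reflection of the arclength parameter, $\Om'$ has a corner at each vertex $v$ of $\Om$ with the same value of $b_v$. We finish by the angle sum argument of \cite[Proposition 4.3]{DGMRV}. The function $b$ is injective on obtuse angles and $\alpha_v$ is obtuse, so the angle of $\Om'$ at $v$ is at most $\alpha_v$. Therefore $\kappa'\ge\kappa$ as measures. Both have mass $2\pi$, so $\kappa'=\kappa$, and the domains are congruent.
\end{proof}

\section{Outlook}\label{s:outlook}

Theorem~\ref{thm:unique} uses only the behavior of the spectrum as $k\to\infty$, and its hypotheses reflect this. The function $b(\alpha)$ is not injective. An angle in $(\pi/3,\pi/2)$ has the same value of $b$ as a certain obtuse angle, and a competitor might open that corner and spread the spare curvature along its sides. Our argument cannot exclude such a competitor. Triangles and quadrilaterals thus remain outside our results, as do regular polygons with an even number of sides. Treating them should require invariants beyond the $o(1)$ asymptotics.

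On the analytic side, it would be interesting to bound $\sigma_k-\nu_k$ in terms of the local size of the curvature measure. The function $P_\Om$ also makes sense for nonconvex Lipschitz domains whose curvature is a finite signed measure. In view of \cite{GMW}, we expect Theorem~\ref{thm:main} to hold for them when they are simply connected.

\end{document}
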